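\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\N{{\mathbb N}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}}
\def\R{{\mathbb R}} \def\F{{\mathbb F}} \def\Fb{\overline{\mathbb F}}
\def\cO{{\mathcal O}} \def\cU{{\mathcal U}} \def\cA{{\mathcal A}}
\def\cC{{\mathcal C}} \def\cP{{\mathcal P}} \def\cJ{{\mathcal J}}
\def\cX{{\mathcal X}} \def\cZ{{\mathcal Z}}
\def\grc{{\mathfrak c}}
\def\bfe{{\mathbf e}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tot}{sum}

\begin{document}
\title[Prime Points on Fermat Hypersurfaces]{Potential Density of Prime Points \\ on Fermat Hypersurfaces}
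\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions of $x_1^k+\cdots+x_n^k=0$ in prime elements of a number field. We show that, over an explicit field depending only on $k$, these solutions are Zariski dense as soon as
\[n\ge 6k.\]
The circle method requires on the order of $k\log k$ prime variables, and the Bombieri--Lang conjecture predicts that at least $k$ are necessary. It follows that rational points are potentially dense on every smooth diagonal hypersurface of degree $k$ in at least $6k$ variables. The proof uses no exponential sums, and applies to any set of algebraic integers as numerous as the $k$th powers.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

For $k\ge2$ and $n\ge3$, the \emph{Fermat hypersurface} $X_{k,n}\subset\mathbb P^{n-1}$ is defined by
\begin{equation}\label{fermat}
x_1^k+\cdots+x_n^k=0.
\end{equation}
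Rational points on a variety over a number field are called \emph{potentially dense} if they become Zariski dense over some finite extension. A central conjecture of Diophantine geometry asserts that this happens for every Fano variety (see \cite{Campana,HT}), and hence for $X_{k,n}$ whenever $n>k$. The Bombieri--Lang conjecture predicts that it never happens when $n<k$.

A finer question, going back to Bourgain, Gamburd and Sarnak \cite{BGS}, asks whether Zariski density persists when the coordinates are required to be prime or almost prime. See \cite{SS} for this saturation problem on complete intersections. We consider its potential form.

\begin{definition}
A \emph{prime point} of $X_{k,n}$ over a number field $K$ is a solution of \eqref{fermat} in which every $x_i$ generates a nonzero prime ideal of $\cO_K$. We write $n_0(k)$ for the least integer such that, for every $n\ge n_0(k)$, the prime points of $X_{k,n}$ over some number field are Zariski dense.
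\end{definition}

For large $k$, the standard source of solutions to diagonal equations is the circle method. The table below records the number of variables it requires in Waring's problem and in the Waring--Goldbach problem. The theorems cited concern representations rather than density, but one expects routine modifications to give density with about the same number of variables.

\begin{center}
\medskip
\begin{tabular}{|c|c|c|}
\hline
Variables & Number required & Attributed to\\
\hline
primes & $(4+o(1))k\log k$ & Hua \cite{Hua}; Kumchev and Wooley \cite{KW}\\
integers & $\lceil k(\log k+4.20032)\rceil$ & Br\"udern and Wooley \cite{BW}\\
integers & $O(k)$ & Chow and Dietmann \cite{CD}\\
integers & $6.873k$ & Davidson \cite{Dav}\\
integers & $(6.1918+o(1))k$ & Davidson and Wooley \cite{DW}\\
\hline
\end{tabular}
\medskip
\end{center}

The recent linear bounds use variables with many prime factors of prescribed sizes, so they do not apply to primes. Our main result is a linear bound for prime points. Let $\rho$ denote the real root of $x^3=x+1$.

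\begin{theorem}\label{ThmPrime}
Let $k\ge2$, and let $K$ be a number field in which $-1$ and $\rho$ are $k$th powers. If $n\ge6k$, then the prime points of $X_{k,n}$ over $K$ are Zariski dense. In particular $n_0(k)\le6k$.
\end{theorem}

Subject to the Bombieri--Lang conjecture, this determines the order of magnitude of $n_0(k)$. Forgetting primality and adjoining $k$th roots of the coefficients, one obtains the following case of the potential density conjecture.

\begin{corollary}\label{CorPot}
Rational points are potentially dense on every smooth diagonal hypersurface of degree $k$ in $n\ge6k$ variables over a number field.
\end{corollary}

For large $k$ this range is wider than any in the table. For small $k$ the circle method does better; see \cite[Table 1]{Dav}. There is also a version over $\Q$, in which powers of $2$ take the place of units.

\begin{theorem}\label{ThmQ}
Let $k\ge2$ and $n\ge6k$. There exist $c_1,\ldots,c_n\in\{\pm2^e:0\le e<k\}$ such that the solutions of
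\[c_1x_1^k+\cdots+c_nx_n^k=0\]
in which every $x_i$ is a prime times a power of $2$ are Zariski dense in this hypersurface.
\end{theorem}

Our method says nothing in the range $k\le n<6k$. It also does not treat \eqref{fermat} in rational primes, and it gives no new bound in the Waring--Goldbach problem itself. The reason is that it needs a multiplier of infinite order, such as $\rho$ or $2$; see section \ref{sec:examples}.

\section{Overview of the Paper}\label{sec:overview}

The only property of the $k$th powers of primes that we use is their number. Let $K$ be a number field of degree $g$. For $E\subset\cO_K\setminus\{0\}$, let $E(P)$ be the set of elements of $E$ all of whose conjugates have absolute value at most $P$.

\begin{definition}
Let $k\ge1$ be real. We say that $E$ is \emph{$k$-large} if
\[\limsup_{P\to\infty}\frac{\log|E(P)|}{\log P}\ge\frac gk.\]
\end{definition}

Write $\Pi$ for the hyperplane $u_1+\cdots+u_n=0$ in affine $n$-space.

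\begin{theorem}\label{ThmMain}
Let $\theta\in\{2,\rho\}$, let $K$ be a number field containing $\theta$, and let $E\subset\cO_K\setminus\{0\}$ be $k$-large. Put
\[\Gamma=\{\pm\theta^vx: v\in\Z_{\ge0},\ x\in E\}.\]
If $n\ge6k$, then $\Gamma^n\cap\Pi$ is Zariski dense in $\Pi$.
\end{theorem}

This contrasts with Laurent's theorem \cite{Laurent}, by which the solutions in a multiplicative group of finite rank are never dense for $n\ge3$.

\begin{proof}[Deduction of Theorems \ref{ThmPrime} and \ref{ThmQ}]
There are $\gg Y/\log Y$ principal prime ideals of $\cO_K$ with norm at most $Y$, and by the unit theorem each has a generator whose conjugates are $O(Y^{1/g})$. So the set $E$ of $k$th powers of prime elements is $k$-large. Take $\theta=\rho$. The $k$th roots of $-1$ and $\rho$ are units, so every element of $\Gamma$ is again the $k$th power of a prime element. By Theorem \ref{ThmMain}, the map $(x_i)\mapsto(x_i^k)$ sends the prime points onto a dense subset of $\Pi$. Their closure in the affine cone \eqref{fermat} therefore has dimension $n-1$. This cone is irreducible, and Theorem \ref{ThmPrime} follows.

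For Theorem \ref{ThmQ} take $K=\Q$ and $\theta=2$. Every element of $\Gamma$ has the form $\pm2^e(2^vp)^k$ with $0\le e<k$. There are finitely many choices for the signs and the exponents $e$, so one choice already gives a dense subset of $\Pi$. We conclude as before.
\end{proof}

To prove Theorem \ref{ThmMain} we deform trivial solutions. Define $(\alpha,\gamma)=(0,1)$ if $\theta=2$, and $(\alpha,\gamma)=(1,3)$ if $\theta=\rho$, so that
\begin{equation}\label{identity}
1+\theta^\alpha=\theta^\gamma.
\end{equation}
A trivial solution is a concatenation of pairs $(b,-b)$ and triples $(b,\theta^\alpha b,-\theta^\gamma b)$. By the pigeonhole principle, a typical sum of more than $k$ elements of $E$ has many other representations. Exchanging one representation for another moves a trivial solution to a nontrivial one. This use of the pigeonhole principle is classical in Tarry's problem \cite{Wright}. The difficulty is that the resulting solutions may satisfy additional polynomial equations.

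In section \ref{sec:pigeon} we pass to a limit in which the exchanges become derivations of a field, and so can be added together. The limit combines the Ehrenfeucht--Mostowski construction of indiscernibles \cite{EM} with a variant of Hrushovski's coarse pseudofinite dimension \cite{Hru}. The comparison of this dimension with transcendence degree follows \cite{Hru} and Bays and Breuillard \cite{BB}.

In section \ref{sec:trivial} we attach to each trivial solution a linear space of directions in which it can be moved. Using \eqref{identity}, we determine how these directions change when one pair is multiplied by a power of $\theta$. In section \ref{sec:generic} we deduce that they sweep out all of $\Pi$, which proves Theorem \ref{ThmMain}. Section \ref{sec:examples} shows that the powers of $\theta$, and the linear dependence on $k$, are both necessary in that theorem.

\section{Application of the Pigeonhole Principle}\label{sec:pigeon}

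Until the end of section \ref{sec:generic} we fix $\theta$, $K$, $E$ and $k$ as in Theorem \ref{ThmMain}. The letter $v$ always denotes a nonnegative integer. Choose $P_\nu\to\infty$ so that the sets $E_\nu=E(P_\nu)$ satisfy $|E_\nu|\ge2$ and
\begin{equation}\label{growth}
P_\nu^{\,g}\le|E_\nu|^{k+o(1)}\qquad(\nu\to\infty).
\end{equation}

\subsection{The Limit Field}
Let $\Omega$ be the set of pairs $(\nu,x)$, where $\nu\in\N$ and $x=(x_i)_{i\in\R}$ is a family of elements of $E_\nu$. By a \emph{random variable} we mean a function on $\Omega$ which depends only on $\nu$ and on the $x_i$ with $i$ in a fixed finite set. We say that it is \emph{supported} on this set. An \emph{event} is a subset of $\Omega$ whose indicator function is a random variable. For each $\nu$, probabilities are computed by taking the $x_i$ independent and uniform in $E_\nu$. An event is \emph{likely} if its probability tends to $1$ as $\nu\to\infty$.

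We write $a_i$ for the random variable $(\nu,x)\mapsto x_i$, and $a_I=(a_i)_{i\in I}$. An increasing bijection $\sigma$ of $\R$ acts on random variables and events by the substitution $a_i\mapsto a_{\sigma(i)}$.

\begin{lemma}\label{LemUltra}
There is an ultrafilter $\cU$ on $\Omega$ which contains every likely event, and for which $A\in\cU$ if and only if $\sigma A\in\cU$, for every event $A$ and every increasing bijection $\sigma$.
\end{lemma}
\begin{proof}
It suffices to show that finitely many likely events, and finitely many events of the form $\{1_A=1_{\sigma A}\}$, have a common point. Let $I$ be a finite set containing a support for each of these likely events, a support for each $A$, and the image of the latter under the corresponding $\sigma$.

An event $A$ supported on $h$ indices defines a two-coloring of the subsequences of length $h$ of any sequence in $E_\nu$. By Ramsey's theorem there is an $M$, independent of $\nu$, such that every sequence in $E_\nu^M$ has a subsequence of length $|I|$ which is monochromatic for each of our colorings. When $\nu$ is large, a union bound gives a sequence in $E_\nu^M$ all of whose subsequences of length $|I|$, viewed as values of $a_I$, lie in the given likely events. A monochromatic subsequence of this sequence gives the required point.
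\end{proof}

Fix such an ultrafilter. Let $\F$ be the set of $K$-valued random variables, two of them being identified when they agree on a member of $\cU$. Then $\F$ is a field containing $K$, and every increasing bijection of $\R$ acts on it as a $K$-automorphism.

We shall work with the $a_i$ for rational $i$, and treat the others as constants. For a random variable $Y$ supported in $\Q$, let $B(Y)\subset\F$ be the subfield of elements represented by functions of $\nu$, of $Y$, and of finitely many $a_j$ with $j$ irrational. Let $\Der(Y)$ be the $\F$-vector space of derivations $\F\to\F$ which vanish on $B(Y)$.

\subsection{The Dimension of a Random Variable}
For $\omega=(\nu,x)\in\Omega$, let $p_X(\omega)$ be the probability, for this $\nu$, that $X$ takes the value $X(\omega)$. Define
\[\delta(X)=\lim_{\cU}\frac{-\log p_X}{\log|E_\nu|}.\]
The following properties are immediate. One has $\delta(a_i)=1$ and $\delta(\sigma X)=\delta(X)$. If $X$ is supported on $I$ then $0\le\delta(X)\le|I|$. If $X$ and $Y$ determine each other then $\delta(X)=\delta(Y)$. If they have disjoint supports then $\delta(X,Y)=\delta(X)+\delta(Y)$.

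\begin{lemma}\label{LemCount}
Suppose that on some event $A\in\cU$ the variable $X$ takes at most $|E_\nu|^{\kappa+o(1)}$ values for each $\nu$ and each value of $Y$. Then $\delta(X,Y)\le\delta(Y)+\kappa$.
\end{lemma}
\begin{proof}
Let $\eps>0$. Summing over the possible values of $(X,Y)$, we see that the event
\[A\cap\{p_{(X,Y)}<|E_\nu|^{-\kappa-\eps}p_Y\}\]
has probability at most $|E_\nu|^{-\eps+o(1)}$. Its complement is therefore likely. Hence $p_{(X,Y)}\ge|E_\nu|^{-\kappa-\eps}p_Y$ on a member of $\cU$, and we let $\eps\to0$.
\end{proof}

\begin{lemma}\label{LemTrans}
Let $i\in\Q$, let $Y$ be supported in $\Q$, and suppose that $\delta(a_i,Y)>\delta(Y)$. Then $a_i$ is transcendental over $B(Y)$, and there is a $D\in\Der(Y)$ with $Da_i=1$.
\end{lemma}
\begin{proof}
Suppose that $a_i$ is algebraic over $B(Y)$. Then, on an event in $\cU$, it is a root of a monic polynomial of fixed degree whose coefficients are functions of $(\nu,Y,a_J)$, where $J$ is a finite set of irrationals. Lemma \ref{LemCount} gives $\delta(a_i,Y,a_J)\le\delta(Y,a_J)$. Subtracting $\delta(a_J)$ contradicts the hypothesis. The derivation exists because $\F$ has characteristic zero.
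\end{proof}

In particular the $a_i$ with $i\in\Q$ are algebraically independent over $K$.

\subsection{The Tangent Spaces}
A \emph{weight} is a finitely supported function $w:\Q\to\cO_K$. We write $\mathbf 1_i$ for the indicator function of $i$. Put
\[S(w)=\sum_iw_ia_i,\qquad T(w)=\bigl\{(w_iDa_i)_{i\in\supp w}:D\in\Der(S(w))\bigr\}.\]
One should think of $T(w)$ as the tangent space to the set of representations of the sum $S(w)$. It is a subspace of $\F^{\supp w}$, the coordinates of each of its vectors add up to zero, and $T(-w)=T(w)$. We extend vectors by zero whenever convenient.

Since $S(w)$ takes $O_w(P_\nu^{\,g})$ values, \eqref{growth} and Lemma \ref{LemCount} show that
\begin{equation}\label{pigeon}
\delta(S(w))\le k\qquad\text{and}\qquad\delta(S(w),S(w'))\le2k
\end{equation}
for all weights $w$ and $w'$. This is the only use we make of the size of $E$.

\begin{lemma}\label{LemMono}
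If $w'$ agrees with $w$ on $\supp w$, then $T(w)\subset T(w')$.
\end{lemma}
\begin{proof}
Put $I=\supp w$, $J=\supp w'\setminus I$ and $Y=S(w)$. For any subfield $B\subset\F$, the vectors $(Da_i)_{i\in I}$ with $D$ vanishing on $B$ form a space whose dimension is the transcendence degree of $B(a_I)$ over $B$.

We claim that this degree is the same for $B(Y)$ and for $B(Y,a_J)$. Consider an algebraic relation among some of the $a_i$, $i\in I$, over $B(Y,a_J)$. Its coefficients involve finitely many irrational indices. Choose an increasing bijection $\sigma$ which fixes these indices, fixes every element of $I$, and moves every element of $J$ to an irrational. Applying $\sigma$ gives a nontrivial relation among the same $a_i$ over $B(Y)$. This proves the claim.

The two spaces are nested, so they are equal. Thus every vector of $T(w)$ comes from some $D\in\Der(Y,a_J)$. Such a $D$ lies in $\Der(S(w'))$ and annihilates $a_j$ for $j\in J$.
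\end{proof}

If $\sigma$ is an increasing bijection with $\sigma(\Q)=\Q$, then $\sigma B(Y)=B(\sigma Y)$. Conjugating derivations by $\sigma$, we see that $\sigma$, applied to each coordinate and to its index, carries $T(w)$ onto $T(w\circ\sigma^{-1})$. We exploit this symmetry through the next lemma.

\begin{lemma}\label{LemStable}
Let $r\in\Q$, and let $R_i$ be subspaces of $\F^m$ indexed by the rationals $i>r$. Suppose that $\sigma R_i=R_{\sigma(i)}$ for every increasing bijection $\sigma$ which preserves $\Q$ and fixes $(-\infty,r]$ pointwise. Then $\sum_{i\in J}R_i=\sum_{i>r}R_i$ for every infinite set $J$ of rationals exceeding $r$.
\end{lemma}
\begin{proof}
Any two finite sets of rationals exceeding $r$, of the same size, are related by such a $\sigma$. So for finite $I$ the dimension of $\sum_{i\in I}R_i$ depends only on $|I|$. It is nondecreasing and bounded, so it takes the same value at some $h$ and at $h+1$. The sum of any $h$ of the subspaces then contains all of them.
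\end{proof}

\section{Analyzing the trivial solutions}\label{sec:trivial}

We distribute the coordinates of a trivial solution among three groups, in such a way that the coordinates within each group are independent.

\begin{definition}
A \emph{configuration} $\grc$ is a finite set $I\subset\Q$, together with an \emph{exponent} $v_i\ge0$ and a \emph{shape}
\[(s_{i,1},s_{i,2},s_{i,3})\in\{(1,0,-1),\ (0,1,-1),\ (1,\theta^\alpha,-\theta^\gamma)\}\]
for each $i\in I$. We call these the first, second and third shapes. The \emph{slots} of $\grc$ are the pairs $(i,l)$ with $s_{i,l}\ne0$. Its \emph{weights} $w^1,w^2,w^3$ are given by $w^l_i=\theta^{v_i}s_{i,l}$.
\end{definition}

By \eqref{identity} one has $w^1+w^2+w^3=0$. Let $\Theta(\grc)$ be the $\F$-vector space with basis $\bfe_{i,l}$ indexed by the slots, and let $\tot$ be the linear form which adds the coordinates. For a vector $m$ supported in $\supp w^l$ we write $m^{(l)}=\sum_im_i\bfe_{i,l}$. Let $L(\grc)$ be the span of the vectors $\ell_i=\sum_ls_{i,l}\bfe_{i,l}$, and define
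\[u(\grc)=\sum_{i\in I}\theta^{v_i}a_i\ell_i,\qquad N(\grc)=L(\grc)+T(w^1)^{(1)}+T(w^2)^{(2)}+T(w^3)^{(3)}.\]
Thus $u(\grc)$ is a trivial solution, and $\tot$ vanishes on $N(\grc)$. If $\grc'$ is obtained by adding indices to $\grc$, then $N(\grc)\subset N(\grc')$ by Lemma \ref{LemMono}.

Suppose that $\grc$ has $n$ slots, and number them, so that $L(\grc)$ becomes a subspace of $\Pi$ defined over $K$. Let $G$ be a polynomial over $K$ in $n$ variables which is not identically zero on $\Pi$. Choose linear coordinates $(X,W)$ on $\Pi$, over $K$, in which $L(\grc)$ is given by $W=0$. Let $H(X,W)$ be the nonzero homogeneous part of $G|_\Pi$ of lowest degree in $W$, and write
\begin{equation}\label{leading}
H(u;\eta)=H(X(u),W(\eta))\qquad(u\in L(\grc),\ \eta\in\Pi).
\end{equation}
This is a nonzero polynomial on $L(\grc)\times\Pi$. Its construction involves only $G$, the shapes and the numbering. It does not involve the exponents or the indices.

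\begin{lemma}\label{LemArc}
If $G$ vanishes on $\Gamma^n\cap\Pi$, then $H(u(\grc);\eta)=0$ for every $\eta\in N(\grc)$.
\end{lemma}
\begin{proof}
Put $S_l=S(w^l)$, and let $u_l=(w_i^la_i)_i$ be the part of $u(\grc)$ in the $l$th group of slots. Let $\cP_l$ be the space of polynomials over $K$, of degree at most $\deg G$, in the variables of this group. At a point $\omega=(\nu,x)$ of $\Omega$, let $\cX_l$ be the set of tuples $(w_i^ly_i)_i$ with $y_i\in E_\nu$ and sum $S_l(\omega)$. Let $\cJ_l\subset\cP_l$ be the subspace vanishing on $\cX_l$. Choose polynomials $G_{l,j}$, for $1\le j\le\dim\cP_l$, which span $\cJ_l$ and depend only on $\nu$ and $S_l(\omega)$. As $\omega$ varies these define polynomials with coefficients in $B(S_l)$, and $G_{l,j}(u_l)=0$.

Since $S_1+S_2+S_3=0$, the set $\cX_1\times\cX_2\times\cX_3$ lies in $\Gamma^n\cap\Pi$, so $G$ vanishes on it. Each $\cP_l/\cJ_l$ embeds in the space of functions on $\cX_l$, and so $G$ has image zero in the tensor product of these three quotients. Hence
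\begin{equation}\label{ideal}
G=\sum_{l,j}G_{l,j}A_{l,j},
\end{equation}
where the polynomials $A_{l,j}$ have bounded degree and may be chosen to depend only on $\nu$, $S_1(\omega)$ and $S_2(\omega)$. We read \eqref{ideal} as an identity over $\F$.

Now let $D_l\in\Der(S_l)$ for $l=1,2,3$. The map $\exp(\tau D_l):\F\to\F[[\tau]]$ is a ring homomorphism which fixes $B(S_l)$. So the tuple $u_l(\tau)=\exp(\tau D_l)u_l$ has sum $S_l$ and is a zero of every $G_{l,j}$. The formal arc $u(\tau)=(u_1(\tau),u_2(\tau),u_3(\tau))$ therefore lies in $\Pi$, and $G(u(\tau))=0$ by \eqref{ideal}. Moreover
\[u(\tau)=u(\grc)+\tau\eta+O(\tau^2),\qquad\eta=(D_1u_1,D_2u_2,D_3u_3).\]
If $e$ is the degree of $H$ in $W$, then the coefficient of $\tau^e$ in $G(u(\tau))$ is $H(u(\grc);\eta)$, which must vanish. Every vector of $N(\grc)$ is congruent modulo $L(\grc)$ to such an $\eta$, and the lemma follows.
\end{proof}

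\subsection{The Core Configuration}
Consider the weights $z$ whose nonzero values are of the form $\theta^v$ and which satisfy $\delta(S(z))=|\supp z|$. Let $t$ be the largest size of the support of such a weight, and call $z$ \emph{maximal} if it attains this size. By \eqref{pigeon} one has $1\le t\le k$.

\begin{lemma}\label{LemMax}
If $z$ is maximal and $i\in\Q\setminus\supp z$, then for every $v$ the space $T(z+\theta^v\mathbf 1_i)$ contains a vector whose $i$th coordinate is $1$.
\end{lemma}
\begin{proof}
Put $Y=S(z)+\theta^va_i$. By maximality $\delta(Y)<t+1$, whereas $\delta(a_i,Y)=\delta(a_i,S(z))=t+1$. Now apply Lemma \ref{LemTrans}.
\end{proof}

A translate of a maximal weight is maximal. So we may choose maximal weights $z_1$ and $z_2$, with supports $I_1$ and $I_2$, such that $\max I_1<\min I_2$. Give the indices of $I_1$ the first shape and those of $I_2$ the second, with the exponents prescribed by $z_1$ and $z_2$. This configuration satisfies
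\begin{equation}\label{joint}
\delta(S(w^1),S(w^2))=|I|.
\end{equation}
Among all configurations which satisfy \eqref{joint} and are obtained from this one by adding indices of the third shape, choose one with the most indices. We call it the \emph{core} $\grc_0$, and write $I_0$ for its index set. By \eqref{pigeon} the core exists, and
\begin{equation}\label{coresize}
|I_0|\le2k.
\end{equation}
From now on $w^1,w^2,w^3$ denote the weights of the core, and $\Theta_0=\Theta(\grc_0)$. Let $Z\subset\Theta_0$ be the span of the $t$ vectors $\bfe_{j,1}$ with $j\in I_1$.

\begin{lemma}\label{LemZ}
If $\grc$ is any configuration containing the core, then $\Theta(\grc)=Z+N(\grc)$.
\end{lemma}
\begin{proof}
We work modulo $N(\grc)$, using Lemmas \ref{LemMono} and \ref{LemMax}. Applying them to $z_1$ shows that every $\bfe_{i,1}$ is congruent to an element of $Z$. Since $T(-w)=T(w)$, they also show that every $\bfe_{i,3}$ is congruent to a combination of the $\bfe_{j,3}$ with $j\in I_1$. For such $j$ one has $\bfe_{j,3}\equiv\bfe_{j,1}$. Finally, applying the lemmas to $z_2$ shows that every $\bfe_{i,2}$ is congruent to a combination of the $\bfe_{j,2}$ with $j\in I_2$, and for such $j$ one has $\bfe_{j,2}\equiv\bfe_{j,3}$.
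\end{proof}

\subsection{Adding One Variable}
Put $r=\max I_0$. For a rational $i>r$ define
\[T_{i,v,1}=T(w^1+\theta^v\mathbf 1_i),\quad T_{i,v,2}=T(w^2+\theta^v\mathbf 1_i),\quad T_{i,v,3}=T(w^3-\theta^v\mathbf 1_i).\]
We write the vectors of these spaces as $(m,\lambda)$, where $\lambda$ is the $i$th coordinate. Let $U_i\subset\Theta_0$ be the span of all $m^{(l)}$ with $(m,0)\in T_{i,v,l}$, as $v$ and $l$ vary, and put
\[U=N(\grc_0)+\sum_{i>r}U_i.\]
The form $\tot$ vanishes on $U$, so it is defined on $\Theta_0/U$.

By Lemmas \ref{LemMono} and \ref{LemMax}, each $T_{i,v,l}$ contains a vector with $\lambda=1$. Hence there is a unique class $\mu_{i,l}(v)\in\Theta_0/U$ such that
\begin{equation}\label{defmu}
m^{(l)}+\lambda\mu_{i,l}(v)=0\quad\text{in }\Theta_0/U\qquad\text{for all }(m,\lambda)\in T_{i,v,l}.
\end{equation}
It satisfies $\tot\mu_{i,l}(v)=1$. The next lemma is the key step of the proof.

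\begin{lemma}\label{LemRec}
The class $\mu_i(v)=\mu_{i,l}(v)$ does not depend on $l$, and for every $v$ one has
\begin{equation}\label{rec}
\mu_i(v)+\theta^\alpha\mu_i(v+\alpha)=\theta^\gamma\mu_i(v+\gamma).
\end{equation}
\end{lemma}
\begin{proof}
Take $(m,1)\in T(z_1+\theta^v\mathbf 1_i)$. This vector lies in both $T_{i,v,1}$ and $T_{i,v,3}$, and $m^{(1)}-m^{(3)}\in L(\grc_0)$. Thus $\mu_{i,1}(v)=\mu_{i,3}(v)$. The same argument with $z_2$ gives $\mu_{i,2}(v)=\mu_{i,3}(v)$.

Next consider
\[Y=\bigl(S(w^1)+\theta^va_i,\ S(w^2)+\theta^{v+\alpha}a_i\bigr).\]
This is the pair of sums obtained by adding $i$ to the core with the third shape and exponent $v$. By the choice of the core, $\delta(Y)<|I_0|+1=\delta(a_i,Y)$. Lemma \ref{LemTrans} provides $D\in\Der(Y)$ with $\theta^vDa_i=1$. By \eqref{identity}, the sum $S(w^3)-\theta^{v+\gamma}a_i$ is also a function of $Y$. Writing $m_l=(w_j^lDa_j)_j$, we therefore have
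\[(m_1,1)\in T_{i,v,1},\qquad(m_2,\theta^\alpha)\in T_{i,v+\alpha,2},\qquad(m_3,-\theta^\gamma)\in T_{i,v+\gamma,3}.\]
On the other hand
\[m_1^{(1)}+m_2^{(2)}+m_3^{(3)}=\sum_{j\in I_0}\theta^{v_j}(Da_j)\ell_j\in L(\grc_0)\subset U.\]
Adding the three instances of \eqref{defmu} gives \eqref{rec}.
\end{proof}

\begin{lemma}\label{LemSpan}
Let $J$ be an infinite set of rationals exceeding $r$. Then the classes $\mu_i(v)$ with $i\in J$ and $v\ge0$ span $\Theta_0/U$.
\end{lemma}
\begin{proof}
For a rational $i>\max I_1$, let $R_i\subset Z$ be the span of all $m^{(1)}$ with $(m,\lambda)\in T(z_1+\theta^v\mathbf 1_i)$ for some $v$ and $\lambda$. Let $R$ be the sum of all the $R_i$. By Lemma \ref{LemStable} one has $R=\sum_{i\in J}R_i$. So, by \eqref{defmu}, the image of $R$ in $\Theta_0/U$ lies in the span of the given classes. In view of Lemma \ref{LemZ}, it suffices to prove that $Z\subset R+N(\grc_0)$.

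Let $j\in I_2$, and take $(m,1)\in T(z_1+\theta^{v_j}\mathbf 1_j)\subset T(w^3)$. Modulo $N(\grc_0)$ we have
\[\bfe_{j,3}\equiv-m^{(3)}\equiv-m^{(1)}\in R_j.\]
Now let $j\in I_1$. Applying Lemma \ref{LemMax} to $T(z_2+\theta^{v_j}\mathbf 1_j)\subset T(w^3)$, we find that $\bfe_{j,1}\equiv\bfe_{j,3}$ is congruent to a combination of the $\bfe_{j',3}$ with $j'\in I_2$. Hence $\bfe_{j,1}\in R+N(\grc_0)$, as required.
\end{proof}

\section{Existence of solutions outside any hypersurface}\label{sec:generic}

Put $f=\dim(\Theta_0/U)-1$. Since $\tot$ vanishes on $U$ we have $f\ge0$. Let $\Fb$ be an algebraic closure of $\F$, and let $\cA$ be the affine hyperplane $\tot=1$ in $(\Theta_0/U)\otimes\Fb$. It has dimension $f$ and contains every $\mu_i(v)$. We first show that the value of an added variable can be prescribed without losing any of these directions.

\begin{lemma}\label{LemCurve}
Let $i>r$ be rational and let $y\in\Fb^{\,\times}$. There is an irreducible set $\cC_i(y)\subset\cA$, whose linear span contains $\mu_i(v)$ for every $v$, such that $\{y\}\times\cC_i(y)$ lies in the Zariski closure of
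\begin{equation}\label{orbit}
\{(\theta^va_i,\mu_i(v)):v\ge0\}\subset\Fb\times\cA.
\end{equation}
\end{lemma}
\begin{proof}
If $\theta=2$, then \eqref{rec} says that $\mu_i(v)$ is independent of $v$. We may take $\cC_i(y)=\{\mu_i(0)\}$.

Suppose that $\theta=\rho$, and let $\rho_1,\rho_2$ be the other roots of $x^3=x+1$. Solving the recurrence \eqref{rec} gives
\[\mu_i(v)=m_0+(\rho_1/\rho)^vm_1+(\rho_2/\rho)^vm_2\]
for certain vectors $m_0,m_1,m_2$. One has $\rho\rho_1\rho_2=1$ and $|\rho_1|=|\rho_2|=\rho^{-1/2}$. In any multiplicative relation among the three roots, taking absolute values shows that the exponent of $\rho$ is the mean of the other two exponents. By Galois conjugation the same holds for each exponent, so the three are equal. The points $(\rho^v,\rho_1^v,\rho_2^v)$ are therefore Zariski dense in the torus $y_0y_1y_2=1$. Putting $y_0=y/a_i$, we see that the closure of \eqref{orbit} contains $\{y\}\times\cC_i(y)$, where
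\[\cC_i(y)=\{m_0+s_1m_1+s_2m_2:s_1s_2=(a_i/y)^3\}.\]
This is the image of a hyperbola. It is irreducible, and its span contains $m_0$, $m_1$ and $m_2$.
\end{proof}

We also need the following standard fact.

\begin{lemma}\label{LemSum}
Let $V_1,\ldots,V_f$ be irreducible closed subsets of $\Fb^f$, none of which lies in an affine hyperplane. Then $V_1+\cdots+V_f$ is Zariski dense in $\Fb^f$.
\end{lemma}
\begin{proof}
Let $W_h$ be the closure of $V_1+\cdots+V_h$, with $W_0=\{0\}$. Each $W_h$ is irreducible. If $\dim W_h=\dim W_{h-1}$, then $W_{h-1}+x=W_h$ for all $x\in V_h$. The translations preserving $W_{h-1}$ then include $V_h-V_h$. They form a closed subgroup of $\Fb^f$, which in characteristic zero is a linear subspace. Hence $W_{h-1}=\Fb^f$. So the dimension increases at every step until it reaches $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $n\ge6k$, and suppose that $\Gamma^n\cap\Pi$ is not dense. Then some polynomial $G$ over $K$ vanishes on this set but not on $\Pi$.

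\medskip
\emph{Step 1: enlarging the core.} By Lemma \ref{LemZ} one has $\dim(U/N(\grc_0))\le t-f-1$. By Lemma \ref{LemStable}, the sum of the $U_i$ is unchanged if finitely many indices are omitted. So we can generate $U$ from $N(\grc_0)$ by successively adjoining at most $t-f-1$ vectors $m^{(l)}$ with $(m,0)\in T_{i,v,l}$, using a new index $i$ each time. Add each of these indices to the core with the corresponding exponent $v$. Give it the second shape if $l=2$, and the first shape otherwise. By Lemma \ref{LemMono}, the resulting configuration $\grc'$ satisfies $U\subset N(\grc')$.

If $n'$ is the number of slots of $\grc'$, then by \eqref{coresize}
\[n'+2f\le4t+3(|I_0|-2t)+2(t-f-1)+2f=3|I_0|-2\le n-2.\]
Every integer greater than $1$ is a sum of twos and threes. We may therefore add further indices to obtain a configuration $\grc_1$ with exactly $n-2f$ slots.

By Lemma \ref{LemZ}, the space $\Theta_0$ has a complement in $\Theta(\grc_1)$ which is contained in $N(\grc_1)$. Let
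\[\pi:\Theta(\grc_1)\to\Theta_0/U\]
be the linear map which is zero on this complement and is the quotient map on $\Theta_0$. Then $\pi$ is surjective, it preserves $\tot$, and $\ker\pi\subset N(\grc_1)$.

\medskip
\emph{Step 2: adding $f$ variable pairs.} Call a rational \emph{free} if it exceeds every index of $\grc_1$. Given distinct free $i_1,\ldots,i_f$ and exponents $v_1,\ldots,v_f$, let $\grc$ be obtained by adding these indices to $\grc_1$, with these exponents and the first shape. It has $n$ slots. We number the slots of $\grc_1$ once and for all, and follow them by $(i_1,1),(i_1,3),\ldots,(i_f,1),(i_f,3)$. The polynomial $H$ of \eqref{leading} is then the same for all these configurations.

In the first argument of $H$, substitute $\theta^{v_j}a_j$ for the coefficient of $\ell_j$, for every index $j$ of $\grc_1$. Leave the remaining $f$ coefficients as variables $Y=(Y_1,\ldots,Y_f)$. Since the $a_j$ are algebraically independent over $K$, the result $H_1(Y;\eta)$ is a nonzero polynomial on $\Fb^f\times\Pi$. Fix $y\in(\Fb^{\,\times})^f$ such that
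\begin{equation}\label{nonzero}
H_1(y;\cdot)\ \text{is not identically zero on }\Pi.
\end{equation}

Write a vector with $n$ coordinates as $\eta=(\xi,\zeta)$, where $\xi$ consists of the first $n-2f$ coordinates, and put $\lambda_h=\zeta_{2h-1}+\zeta_{2h}$. For $\beta=(\beta_1,\ldots,\beta_f)\in\cA^f$ define
\[\Pi(\beta)=\Bigl\{(\xi,\zeta):\pi(\xi)+\sum_{h=1}^f\lambda_h\beta_h=0\Bigr\}\subset\Pi.\]
Let $\cZ$ be the set of $((Y_h,\beta_h))_{h\le f}\in(\Fb\times\cA)^f$ for which $H_1(Y;\cdot)$ vanishes on $\Pi(\beta)$. A linear section of $\pi$ gives a parametrization of $\Pi(\beta)$ which is polynomial in $\beta$. Hence $\cZ$ is Zariski closed.

Take $\beta_h=\mu_{i_h}(v_h)$. By \eqref{defmu} and Lemma \ref{LemMono}, both $\bfe_{i_h,1}$ and $\bfe_{i_h,3}$ are congruent modulo $N(\grc)$ to any lift of $\beta_h$ to $\Theta_0$. Since $\ker\pi\subset N(\grc)$, the $\F$-points of $\Pi(\beta)$ lie in $N(\grc)$. They are dense in $\Pi(\beta)$, so Lemma \ref{LemArc} gives
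\[\bigl((\theta^{v_h}a_{i_h},\mu_{i_h}(v_h))\bigr)_{h\le f}\in\cZ.\]
The exponents $v_h$ may be varied independently. By Lemma \ref{LemCurve} it follows that
\begin{equation}\label{curves}
\prod_{h=1}^f\bigl(\{y_h\}\times\cC_{i_h}(y_h)\bigr)\subset\cZ
\end{equation}
for all distinct free $i_1,\ldots,i_f$.

\medskip
\emph{Step 3: varying the indices.} For each $h$, let $V_h$ be minimal among the closed subsets of $\cA$ which contain $\cC_i(y_h)$ for infinitely many free $i$. Let $J_h$ be the set of these $i$. Since each $\cC_i(y_h)$ is irreducible, minimality implies that $V_h$ is irreducible. It also implies that the union of the $\cC_i(y_h)$, over any infinite subset of $J_h$, is dense in $V_h$. We may therefore take closures in \eqref{curves} one factor at a time, avoiding at each stage the finitely many indices used in the later factors. This gives
\[\prod_{h=1}^f\bigl(\{y_h\}\times V_h\bigr)\subset\cZ.\]
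By Lemmas \ref{LemSpan} and \ref{LemCurve}, each $V_h$ spans $(\Theta_0/U)\otimes\Fb$. So it lies in no proper affine subspace of $\cA$.

Fix any $\zeta$ for which all the $\lambda_h$ are nonzero. By Lemma \ref{LemSum}, applied to translates of the sets $\lambda_hV_h$, the sum $\lambda_1V_1+\cdots+\lambda_fV_f$ is dense in the affine hyperplane $\tot=\sum_h\lambda_h$. We have shown that $H_1(y;(\xi,\zeta))=0$ whenever $-\pi(\xi)$ lies in this sum. Since $\pi$ is surjective and preserves $\tot$, these $\xi$ are dense among all those with $(\xi,\zeta)\in\Pi$. Hence $H_1(y;\cdot)$ vanishes on the nonempty open subset of $\Pi$ on which $\lambda_1\cdots\lambda_f\ne0$. This contradicts \eqref{nonzero}, and the theorem is proved.
\end{proof}

\section{Necessity of the hypotheses}\label{sec:examples}

We end with two examples, in which $K=\Q$. The first shows that Theorem \ref{ThmMain} fails without the powers of $\theta$, however many variables are allowed.

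\begin{lemma}
There is a $6$-large set $E\subset\N$ such that, for every $n\ge3$, the points of $\Pi$ with coordinates in $\pm E$ are not Zariski dense.
\end{lemma}
\begin{proof}
Let $E$ consist of the squares $(Q+h)^2$ with $Q=2^{3^j}$ for some $j\ge1$ and $0\le h\le Q^{1/3}$. This set is $6$-large. Consider a solution of $\sum_i\eps_ix_i^2=0$ with $\eps_i=\pm1$, $x_i>0$ and $x_i^2\in E$. Let $Q$ be the largest scale which occurs, and let $x_i=Q+h_i$, for $i\in I$, be the terms at this scale. Then
\[Q^2\sum_{i\in I}\eps_i+2Q\sum_{i\in I}\eps_ih_i=O_n(Q^{2/3}).\]
For large $Q$ both sums must vanish, whence $\sum_{i\in I}\eps_ix_i=0$. So all but finitely many solutions come from finitely many hyperplane sections of the irreducible quadrics $\sum_i\eps_ix_i^2=0$. These sections have dimension $n-2$.
\end{proof}

The second shows, unconditionally, that the bound $6k$ in Theorem \ref{ThmMain} cannot be replaced by $k+1$.

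\begin{lemma}
For every $n\ge3$ there is an $(n-1)$-large set $E\subset\N$ for which, with $\theta=2$, the set $\Gamma^n\cap\Pi$ is not Zariski dense in $\Pi$.
\end{lemma}
\begin{proof}
Call a relation $\sum_j\pm2^{v_j}x_j=0$ with at most $n$ terms \emph{minimal} if no nonempty proper subsum vanishes. Examine the positive integers in increasing order. Put $x$ in $E$ unless some minimal relation among $x$ and the elements already chosen involves both $x$ and one of these elements.

Suppose that $x\le P$ is rejected. Then $x$ is determined by the signs, the exponents and the other elements in such a relation, and there are at most $n-1$ other elements. We may normalize the least exponent to be zero. Consecutive exponents then differ by at most $\log_2(nP)$, since otherwise the terms below the gap would have sum zero. It follows that
\[P\ll_n|E(P)|^{n-1}(\log P)^n,\]
so $E$ is $(n-1)$-large.

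By construction, every minimal relation among elements of $E$ involves only one element. Its least exponent must then occur at least twice. So every point of $\Gamma^n\cap\Pi$ satisfies $u_i=\pm u_j$ for some $i\ne j$.
\end{proof}

\end{document}
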